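\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{property}[theorem]{Property}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\mt}{\widetilde{M}}
\DeclareMathOperator{\arccosh}{arccosh}

\begin{document}

\title[Marked length spectrum of Anosov flows]{The Marked Length Spectrum of Anosov Flows in $3$-Manifolds}
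\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The marked length spectrum of a flow records the shortest period in each free homotopy class. For an Anosov flow in dimension three such a class can contain infinitely many closed orbits, and the spectrum gives the period of only one of them. We prove that it nevertheless determines the flow up to time preserving conjugacy, for every $\RR$-covered flow and every transitive flow without periodic Seifert pieces. This extends the rigidity theorem of Otal and Croke to all Anosov Reeb flows in dimension three. We also obtain the exact asymptotics in the counting problem of Plante and Thurston, for which only coarse estimates were known. Both results come from showing that, even when a flow is not quasigeodesic, almost all of its closed orbits measure distance efficiently.
\end{abstract}

\maketitle

\section*{Introduction}

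The \emph{marked length spectrum} of a flow $\Phi$ on a closed manifold $M$ is the function
$$\LL_\Phi:\{\text{conjugacy classes of }\pi_1(M)\}\longrightarrow(0,\infty]$$
which assigns to a class the least period of a closed trajectory representing it. The trajectory may run several times around an orbit, and the value is $\infty$ if there is none. Burns and Katok \cite{BK85} asked whether this function determines a negatively curved metric. For surfaces this was proved by Otal \cite{Ota90} and Croke \cite{Cro90}, and it was extended to surfaces with Anosov geodesic flow in \cite{GLP25}. The dynamical half of these theorems says that two such geodesic flows with the same spectrum are conjugate.

In this article we study the same question for general Anosov flows in dimension three. Its topological part is understood. Barthelm\'e and Mann \cite{BM24}, and Barthelm\'e, Frankel and Mann \cite{BFM25}, showed that the set of classes represented by closed orbits usually determines the flow up to orbit equivalence. For geodesic flows one passes from an orbit equivalence to a conjugacy by the theorem of Liv\v{s}ic, because each class contains a single orbit.

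This last step breaks down in general. Fenley \cite{Fen94} found Anosov flows in which every closed orbit is freely homotopic to infinitely many others. Infinite classes occur in every $\RR$-covered flow which is not orbit equivalent to an algebraic one \cite{BF17}. A time change can alter which orbit of a class is the shortest, and it can do so differently in different classes. Thus equality of spectra does not say that any particular orbit equivalence preserves any particular period. Our main result overcomes this.

\begin{theorem}\label{main}
Let $\Phi$ and $\Psi$ be transitive Anosov flows on a closed $3$-manifold $M$. Suppose that $\Phi$ is $\RR$-covered, or has no periodic Seifert piece. If $\LL_\Phi=\LL_\Psi$, then there is a homeomorphism $F$ of $M$, homotopic to the identity, such that $F\circ\Phi_t=\Psi_t\circ F$ for all $t$.

Without the hypothesis on $\Phi$, the transitive Anosov flows on $M$ with spectrum $\LL_\Phi$ fall into finitely many such conjugacy classes.
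\end{theorem}

A Seifert piece of the JSJ decomposition is \emph{periodic} if a power of its fiber is represented by a closed trajectory. So the first part applies to all Anosov flows on hyperbolic manifolds. It also applies to all Anosov Reeb flows, where it takes the following form.

\begin{corollary}\label{contact}
Let $\lambda_1,\lambda_2$ be contact forms on a closed $3$-manifold whose Reeb flows are Anosov. If they have the same least action in every free homotopy class, then $\lambda_1=F^*\lambda_2$ for a diffeomorphism $F$ homotopic to the identity.
\end{corollary}

The method also counts the values of the spectrum. Let $\PP(t)$ be the set of closed orbits of least period at most $t$, and let $C(t)$ be the number of classes $c$ with $\LL_\Phi(c)\le t$. Plante and Thurston \cite{PT72} asked whether $C(t)$ grows exponentially. Barthelm\'e and Fenley \cite{BF17} proved this in dimension three. For transitive flows they showed that
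\begin{equation}\label{BF}
\limsup_{t\to\infty}\tfrac1t\log C(t)=h,
\end{equation}
where $h$ is the topological entropy. They contrast their coarse bounds with the precise asymptotics available for homology classes. We find the precise asymptotics.

\begin{theorem}\label{count}
Let $\Phi$ be a transitive Anosov flow on a closed $3$-manifold which is not Seifert fibered. There is $\epsilon>0$ such that
$$C(t)=\#\PP(t)+O\big(e^{(h-\epsilon)t}\big).$$
In particular, unless $\Phi$ is a suspension with constant roof function,
$$C(t)\sim \frac{e^{ht}}{ht}.$$
\end{theorem}

\begin{remark}
Thus a typical orbit of $\PP(t)$ is the only one of period at most $t$ in its class, even when every class containing an orbit contains infinitely many. Seifert manifolds have to be excluded in Theorem \ref{count}, because in a fiberwise cover of a geodesic flow the deck transformations preserve both periods and free homotopy classes. They are allowed in Theorem \ref{main}.
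\end{remark}

\subsection*{Ideas behind the proofs}
The difficult case is that of skew $\RR$-covered flows. There the orbits homotopic to $\alpha$ or to its inverse form a sequence $\eta^k\alpha$, $k\in\ZZ$, where $\eta$ is an orbit equivalence from the flow to its reverse. For one fixed $k$, the periods of $\alpha$ and $\eta^k\alpha$ can be compared by a known thermodynamic argument. The problem is to control all $k$ at once.

For this, in toroidal manifolds, we look at how orbits cross tori, as do Chanda and Fenley \cite{CF22}. They prove that generalized Franks--Williams flows are quasigeodesic by following orbits across the gluing tori. Each torus has a small bad region around finitely many closed curves, and an orbit which crosses elsewhere moves efficiently away from the lifted torus.

Our flows are in general not quasigeodesic \cite{Fen94,BF17}, so we cannot use the estimates of \cite{CF22}. In our setting, each passage through a good region of a JSJ torus is a step which the orbit never takes back, and all but exponentially few closed orbits make such steps at a definite rate. Two homotopic orbits which are both efficient in this sense must come close to each other in the universal cover, and this bounds $k$. In hyperbolic manifolds the closed geodesic takes the place of the tori.

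The use of hyperbolic geometry and of the JSJ decomposition to study the orbits $\eta^k\alpha$ goes back to \cite{BF17}. The bounds on $k$ obtained there grow with $t$. The new point is a bound independent of $t$, outside an exponentially small set of orbits (Corollary \ref{key}).

\section{Preliminaries}

Throughout, $M$ is a closed connected $3$-manifold, $\Gamma=\pi_1(M)$, and flows are smooth, transitive and Anosov. Their lifts to finite connected covers are again transitive and have the same entropy. A closed orbit $\alpha$ has least period $\ell(\alpha)=\ell_\Phi(\alpha)$. Traversed once in the direction of the flow, it defines a conjugacy class $[\alpha]$. The sets $\PP(t)$ have exponential growth rate $h>0$.

An \emph{orbit equivalence} is a homeomorphism taking orbits to orbits. It may preserve or reverse their direction.

\begin{definition}
A family of subsets $B(t)\subset\PP(t)$ is \emph{negligible} if $\#B(t)=O(e^{(h-\epsilon)t})$ for some $\epsilon>0$.
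\end{definition}

A finite union of negligible families is negligible.

\subsection{Comparing periods}
For a positive H\"older function $f$ on $M$, let $\delta(f)$ be the exponential growth rate of $\#\{\alpha:\int_\alpha f\le t\}$. So $\delta(1)=h$.

\begin{property}[\cite{BR75,PP90}]\label{thermo}
We have $\delta(f)=\max_\nu h_\nu/\int f\,d\nu$, where $\nu$ runs over the invariant probability measures and $h_\nu$ is the entropy of $\nu$. The maximum is attained at a unique measure $\nu_f$, which has full support. If $\nu_f=\nu_{f'}$, then $\delta(f)\int_\alpha f=\delta(f')\int_\alpha f'$ for every closed orbit $\alpha$.
\end{property}

\begin{property}[{\cite[Sections 19.1, 19.2]{KH95}}]\label{livsic}
Let $\theta$ be a direction preserving orbit equivalence from $\Phi$ to $\Psi$. There is a positive H\"older function $f$ such that $\ell_\Psi(\theta\alpha)=\int_\alpha f$ for every closed orbit $\alpha$ of $\Phi$. If $\theta$ preserves all periods, then it is homotopic along orbits to a conjugacy.
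\end{property}

To obtain $f$, make $\theta$ H\"older by sliding along orbits, and define $f$ by $\theta(\Phi_1p)=\Psi_{f(p)}(\theta p)$ in the universal cover. The last assertion is Liv\v{s}ic's theorem.

We need two consequences. The first is a standard large deviation estimate. The second is a form of the strict convexity used by Burger \cite{Bur93} and by Schwartz and Sharp \cite{SS93}; compare also \cite{DM24}.

\begin{lemma}\label{visits}
Let $\psi\ge0$ be a smooth function on $M$ which is not identically zero. There is $\kappa>0$ such that $\{\alpha\in\PP(t):\int_\alpha\psi\le\kappa t\}$ is negligible.
\end{lemma}

\begin{proof}
The measure $\nu=\nu_{1+\psi}$ has full support, so $\delta(1+\psi)=h_\nu/(1+\int\psi\,d\nu)<h$. The orbits in question satisfy $\int_\alpha(1+\psi)\le(1+\kappa)t$. Choose $\kappa$ with $(1+\kappa)\delta(1+\psi)<h$.
\end{proof}

\begin{lemma}\label{clocks}
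Let $\theta$ be an orbit equivalence between flows $\Phi$ and $\Psi$ with the same entropy $h$. Either $\theta$ preserves all periods, or $\{\alpha\in\PP(t):\ell_\Psi(\theta\alpha)\le t\}$ is negligible.
\end{lemma}

\begin{proof}
Reversing $\Psi$ changes neither its periods nor its entropy, so we may assume that $\theta$ preserves direction. Take $f$ from Property \ref{livsic}. Then $\delta(f)=h$.

Put $f'=(1+f)/2$ and $\nu=\nu_{f'}$. The orbits in question satisfy $\int_\alpha f'\le t$. If they are not negligible then $\delta(f')\ge h$, that is,
$$2h_\nu\ \ge\ h+h\int f\,d\nu .$$
On the other hand $h_\nu\le h$ and $h_\nu\le h\int f\,d\nu$. Both are therefore equalities, and so $\nu_1=\nu=\nu_f$. By Property \ref{thermo}, $\int_\alpha f=\ell_\Phi(\alpha)$ for all $\alpha$.
\end{proof}

\subsection{The orbit space}
The space $\OO$ of orbits of the lifted flow on $\mt$ is a plane, with transverse stable and unstable foliations which are preserved by $\Gamma$ \cite{Bar95a,Fen94}. We regard $x\in\OO$ both as a point and as a line in $\mt$.

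If $x$ is a lift of a closed orbit $\alpha$, its stabilizer is infinite cyclic. We write $g_x$ for the generator which moves $x$ forward, so $g_x\in[\alpha]$. A leaf contains at most one point with nontrivial stabilizer.

A \emph{lozenge} is a region of $\OO$ foliated like a rectangle with two opposite corners removed. The two remaining vertices are its \emph{corners}, and its sides are four half leaves issuing from them. We use two features of this picture. The leaves containing the two sides adjacent to a missing corner are disjoint. Every stable leaf meeting the interior of the lozenge intersects every unstable leaf meeting the interior.

The flow is \emph{$\RR$-covered} if its stable leaf space is homeomorphic to $\RR$.

\begin{property}[\cite{Bar95a,Fen94,Fen95,Fen98}]\label{tri}
If a nontrivial element of $\Gamma$ fixes two distinct points of $\OO$, then both are corners of lozenges. Moreover, exactly one of the following holds.
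\begin{enumerate}
\item $\Phi$ is orbit equivalent to a suspension, and there are no lozenges.
\item $\Phi$ is not $\RR$-covered, and there are two lozenges sharing a side.
\item $\Phi$ is $\RR$-covered and not orbit equivalent to a suspension. It is then called \emph{skew}.
\end{enumerate}
\end{property}

Let $P(\Phi)$ be the set of classes $c$ for which $\LL_\Phi(c)$ or $\LL_\Phi(c^{-1})$ is finite.

\begin{theorem}[\cite{BM24,BFM25}]\label{top}
Up to orbit equivalences homotopic to the identity, there are finitely many transitive Anosov flows $\Psi$ on $M$ with $P(\Psi)=P(\Phi)$. If $\Phi$ is $\RR$-covered or has no periodic Seifert piece, there is only one.
\end{theorem}

\subsection*{Plan of the article}
Section \ref{S2} treats the flows which are not skew. Section \ref{S3} describes the structure of skew flows. Section \ref{S4} contains the key estimates, first for hyperbolic and then for toroidal manifolds. The theorems are proved in Section \ref{S5}.

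\section{Flows which are not skew and solitary orbits}\label{S2}

\begin{definition}
A closed orbit $\alpha$ with lift $x$ is \emph{solitary} if $x$ is the only fixed point of $g_x$ in $\OO$.
\end{definition}

A closed trajectory representing $[\alpha]$ or $[\alpha]^{-1}$ has a lift fixed by $g_x$. Hence, if $\alpha$ is solitary, it is the only closed trajectory in $[\alpha]$, and there is none in $[\alpha]^{-1}$.

\begin{proposition}\label{solitary}
If $\Phi$ is not skew, the orbits of $\PP(t)$ which are not solitary form a negligible family.
\end{proposition}

\begin{proof}
In case (1) of Property \ref{tri} every closed orbit is solitary. So assume that $\Phi$ is not $\RR$-covered. We first find an open set containing no corners, using the non-corner criterion of \cite{BFM25}.

Orient both foliations of $\OO$, and let $\Gamma_1$ be the finite index subgroup preserving both orientations. The four quadrants at a point are labelled by pairs of signs. A lozenge which occupies the quadrant $(a,b)$ at one corner occupies $(-a,-b)$ at the other. Call $ab$ the \emph{sign} of the lozenge. It is invariant under $\Gamma_1$. Two lozenges sharing a side have opposite signs, so there are lozenges $Q_+$ and $Q_-$ of both signs.

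\begin{claim}
A point $z$ in the interior of a lozenge $Q$ is not a corner of any lozenge of the opposite sign.
\end{claim}

\begin{proof}
Such a lozenge $Q'$ would lie in a quadrant of $z$ facing a missing corner of $Q$. The two half leaves bounding this quadrant are sides of $Q'$. They cross the two sides of $Q$ adjacent to that missing corner. So the leaves containing these two sides of $Q$ both meet the interior of $Q'$. One is stable and the other unstable, hence they intersect. But they are disjoint.
\end{proof}

The open set $\Gamma_1(\operatorname{int}Q_+)\cap\Gamma_1(\operatorname{int}Q_-)$ is nonempty, because the flow on $\mt/\Gamma_1$ is transitive. By the claim it contains no corner. The orbits in it project to a nonempty open subset $U$ of $M$, and by Property \ref{tri} every closed orbit meeting $U$ is solitary. Now apply Lemma \ref{visits} to a function $\psi$ supported in $U$.
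\end{proof}

\section{Structure of Skew Flows}\label{S3}

Let $\Phi$ be skew. We call it \emph{oriented} if $\Gamma$ preserves the orientation of the stable leaf space. This can always be arranged in a cover of degree at most two.

\begin{property}[\cite{Bar95a,Fen94}]\label{eta}
Let $\Phi$ be an oriented skew flow. Then $M$ is orientable, and there is a homeomorphism $\eta$ of $\OO$ with the following properties.
\begin{enumerate}
\item It commutes with $\Gamma$ and exchanges the two foliations. It is induced by a direction reversing orbit equivalence from $\Phi$ to itself which is homotopic to the identity. We denote this map by $\eta$ as well.
\item The points $x$ and $\eta x$ are the corners of a lozenge. If $g\neq1$ fixes $x$, then the fixed points of $g$ are exactly the points $\eta^kx$, $k\in\ZZ$.
\item The stable leaf space can be identified with $\RR$ so that $\eta^2$ acts as translation by $1$. If $s(x)$ denotes the stable leaf of $x$, then $s(x)<s(\eta x)<s(x)+1$.
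\end{enumerate}
\end{property}

By (1), the points $x$ and $\eta^kx$ have the same stabilizer. If it is nontrivial, then $g_{\eta^kx}=g_x$ for even $k$, and $g_{\eta^kx}=g_x^{-1}$ for odd $k$. By (2), the closed trajectories in $[\alpha]$ are therefore the orbits $\eta^k\alpha$ with $k$ even, each traversed once. Those in $[\alpha]^{-1}$ are the ones with $k$ odd.

There are three possibilities for $M$.
\begin{itemize}
\item $M$ is Seifert fibered. Then $\Phi$ is orbit equivalent to a finite lift of the geodesic flow of a hyperbolic orbifold \cite{Ghy84,Bar96}. The fiber acts on $\OO$ as a nonzero even power of $\eta$.
\item $M$ is hyperbolic.
\item $M$ has a nontrivial JSJ decomposition and is not covered by a torus bundle. We call this the \emph{toroidal case}.
\end{itemize}
This follows from geometrization, since $M$ is irreducible and Anosov flows on torus bundles are orbit equivalent to suspensions \cite{Pla81}.

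Fix a Riemannian metric on $M$, taking the hyperbolic one in the second case. Let $v$ be an upper bound for the speed of the flow. For $x,y\in\OO$, let $d(x,y)$ be the infimum of the distances between points of the two lines in $\mt$. The next lemma is due to Barthelm\'e and Fenley \cite{BF17}. We include the short proof.

\begin{lemma}\label{apart}
There is $A>0$ such that $|k|\le A\big(1+d(x,\eta^kx)\big)$ for all $x\in\OO$ and $k\in\ZZ$.
\end{lemma}

\begin{proof}
View $s$ as a continuous function on $\mt$. For an integer $B$, the condition $|s(p)-s(q)|\le B$ is $\Gamma$-invariant, since $\Gamma$ commutes with translation by $1$. By compactness of $M$, there is $B$ for which it holds whenever $d(p,q)\le1$. Hence $|s(p)-s(q)|\le B(1+d(p,q))$ for all $p,q$. By Property \ref{eta}(3), $|s(\eta^kx)-s(x)|\ge(|k|-1)/2$.
\end{proof}

In the toroidal case we call the lifts of the JSJ tori to $\mt$ \emph{walls}. They are disjoint separating planes, they form a locally finite family, and they correspond to the edges of the Bass--Serre tree. We use two facts about them.

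\begin{theorem}[\cite{WZ10,CS19}]\label{acyl}
In the toroidal case there is $N$ such that only the identity of $\Gamma$ fixes $N$ consecutive edges of a geodesic in the Bass--Serre tree.
\end{theorem}

\begin{theorem}[Barbot \cite{Bar95b,Bar96}]\label{birk}
Let $\Phi$ be an oriented skew flow, and let $W$ be a wall with stabilizer $Z\cong\ZZ^2$. There are $x_0\in\OO$ and a properly embedded $Z$-invariant plane $S\subset\mt$, with $S/Z$ a torus, of the following form. It is the union of the orbits $\eta^ix_0$, $i\in\ZZ$, and of open bands transverse to the flow. The $i$-th band projects homeomorphically onto the interior of the lozenge with corners $\eta^ix_0$ and $\eta^{i+1}x_0$.
\end{theorem}

This is the lift of a quasi-transverse torus. We do not need that torus to be embedded in $M$. The lozenges have disjoint interiors, so an orbit which meets a band meets $S$ exactly once.

\section{Analysis of the Closed Orbits}\label{S4}

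In this section $\Phi$ is an oriented skew flow and $M$ is not Seifert fibered. For a closed orbit $\alpha$ with lift $x$, let $|\alpha|$ be the translation length of $g_x$. It is measured in $\HH^3$ in the hyperbolic case, and in the Bass--Serre tree in the toroidal case.

We prove two propositions. The first replaces the quasigeodesic property.

\begin{proposition}\label{efficient}
There is $\kappa>0$ such that $\{\alpha\in\PP(t):|\alpha|\le\kappa t\}$ is negligible.
\end{proposition}

\begin{proposition}\label{close}
For every $R>0$ there is $K$ such that, for every closed orbit $\alpha$ and every $k\in\ZZ$,
$$\ell(\alpha)+\ell(\eta^k\alpha)\le R\,|\alpha|\quad\Longrightarrow\quad|k|\le K.$$
\end{proposition}

\subsection{Closed orbits in hyperbolic manifolds}

\begin{lemma}\label{hyp}
Suppose that $M$ is hyperbolic, and let $x$ be a lift of a closed orbit $\alpha$. Then
$$d(x,\eta^kx)\le2\arccosh\Big(1+v\,\frac{\ell(\alpha)+\ell(\eta^k\alpha)}{|\alpha|}\Big).$$
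\end{lemma}

\begin{proof}
Denote the right hand side by $2r$. In $\HH^3/\langle g_x\rangle$ the lines $x$ and $\eta^kx$ become closed curves of total length at most $v(\ell(\alpha)+\ell(\eta^k\alpha))$. Both are homotopic, up to direction, to the core geodesic, which has length $|\alpha|$. So the nearest point projection maps each of them onto the core.

At distance at least $r$ from the core, this projection divides lengths by at least $\cosh r$. The parts of the two curves which lie there thus project to a set of measure at most
$$v\big(\ell(\alpha)+\ell(\eta^k\alpha)\big)/\cosh r<|\alpha|.$$
A point of the core outside this set is within distance $r$ of both curves. The lemma follows by lifting to $\HH^3$.
\end{proof}

\begin{proof}[Proof of Propositions \ref{efficient} and \ref{close} in the hyperbolic case]
Proposition \ref{close} follows at once from Lemmas \ref{apart} and \ref{hyp}.

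The number $|\alpha|$ is at least the systole of $M$. So the same two lemmas give a constant $A'$ such that, for $t\ge2$, if $\alpha$ and $\eta^k\alpha$ are both in $\PP(t)$ then $|k|\le A'\log t$. Hence
\begin{equation}\label{log}
\#\{\alpha\in\PP(t):[\alpha]=c\}\le 2A'\log t+1\quad\text{for every class }c.
\end{equation}
By the volume growth of $\HH^3$, there are $O(e^{2\kappa t})$ conjugacy classes with translation length at most $\kappa t$. Taking $\kappa=h/4$, the family in Proposition \ref{efficient} has $O(e^{ht/2}\log t)$ elements.
\end{proof}

\begin{remark}
The best previous bound uniform in $c$ was of order $\sqrt t\log t$ \cite{BF17}. The order $\log t$ in \eqref{log} is optimal, by the lower bound proved there for each infinite class.
\end{remark}

\subsection{Closed orbits crossing the tori}
Now consider the toroidal case. Fix a wall $W$, and take $Z$ and $S$ from Theorem \ref{birk}. The tangent orbits $\eta^ix_0$ play the role of the bad region of \cite{CF22}, since an orbit passing near them follows $S$ for a long time.

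Choose a small closed disk $\widetilde\Delta$ inside one of the bands, which projects injectively to a disk $\Delta\subset M$. Let $n(\alpha)$ be the number of times that a closed orbit $\alpha$ meets $\Delta$ in one period.

\begin{lemma}\label{cross}
Every closed orbit satisfies $|\alpha|\ge n(\alpha)$.
\end{lemma}

\begin{proof}
We first show that a crossing of a band is never undone.

\begin{claim}\label{sep}
Let $x$ be a lift of a closed orbit which meets a band of $S$. Then the two ends of $x$ eventually lie on opposite sides of $W$.
\end{claim}

\begin{proof}
Write $g=g_x$. The point $x$ is in the interior of the lozenge with corners $\eta^ix_0$ and $\eta^{i+1}x_0$, for some $i$.

Suppose that a nontrivial power $g^m$ belongs to $Z$. It then preserves this lozenge, and since the flow is oriented it fixes both corners. So it fixes the intersection point of the stable leaf of $x$ with the unstable leaf of $\eta^ix_0$. This gives two fixed points on one stable leaf, which is impossible.

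The walls $g^{-m}W$, $m\in\ZZ$, are therefore distinct. By local finiteness, $d(g^mp,W)\to\infty$ as $|m|\to\infty$ for any point $p$. Hence both ends of $x$ leave every bounded neighborhood of $W$.

The tori $S/Z$ and $W/Z$ are homotopic in the aspherical manifold $\mt/Z$, so together they bound a compact chain. It follows that a path whose endpoints are far enough from $W$ crosses $S$ and $W$ with the same parity. The line $x$ crosses $S$ exactly once, and the claim follows.
\end{proof}

Assume $n(\alpha)>0$, and let $x$ be a lift of $\alpha$. Each time that $x$ passes over $\Delta$, it meets $\gamma\widetilde\Delta$ for a unique $\gamma\in\Gamma$. By Claim \ref{sep} applied to $\gamma^{-1}x$, the wall $\gamma W$ separates the ends of $x$. Thus $g_x$ acts on the tree as a translation, and $\gamma W$ is an edge of its axis.

Different passages give different walls. Indeed $\gamma W=\gamma'W$ implies $\gamma S=\gamma'S$, and $x$ meets this plane only once. The assignment of walls to passages commutes with $g_x$. So the axis has at least $n(\alpha)$ edges modulo $g_x$.
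\end{proof}

\begin{proof}[Proof of Proposition \ref{efficient} in the toroidal case]
Choose a nonzero smooth function $\psi$ with $0\le\psi\le1$, supported in the open set $\Phi_{(0,1)}(\operatorname{int}\Delta)$. Then $\int_\alpha\psi\le n(\alpha)\le|\alpha|$ for every closed orbit, and Lemma \ref{visits} applies.
\end{proof}

A curve which crosses many consecutive walls in a short time has little choice of where to do it.

\begin{lemma}\label{pin}
For every $r>0$ there is $D$ with the following property. Let $W_0,\dots,W_N$ be consecutive walls along a geodesic of the tree. If each of $p,q\in\mt$ is within distance $r$ of all of these walls, then $d(p,q)\le D$.
\end{lemma}

\begin{proof}
Let $E\subset\mt$ be a compact set whose translates cover $\mt$. Only finitely many walls come within distance $r$ of $E$. They form finitely many ordered $(N+1)$-tuples of consecutive walls. By Theorem \ref{acyl}, the set $G$ of elements of $\Gamma$ taking one of these tuples to another is finite.

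Choose $\gamma,\gamma'\in\Gamma$ with $\gamma p\in E$ and $\gamma'q\in E$. Both elements take $(W_0,\dots,W_N)$ to one of these tuples, so $\gamma'\gamma^{-1}\in G$. Hence $\gamma'p\in GE$, and $d(p,q)\le\operatorname{diam}(E\cup GE)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{close} in the toroidal case]
Let $x$ be a lift of $\alpha$, and put $g=g_x$ and $\tau=|\alpha|$. The hypothesis forces $\tau>0$. Let $W_j$, $j\in\ZZ$, be the walls along the axis of $g$, so that $gW_j=W_{j+\tau}$.

Parametrize the lines $x$ and $\eta^kx$ by flow time, reversing the second if necessary so that $g$ moves both forward. Let $a_j$ and $b_j$ be the first times at which they meet $W_j$. Both sequences are increasing, and
$$a_{j+\tau}=a_j+\ell(\alpha),\qquad b_{j+\tau}=b_j+\ell(\eta^k\alpha).$$
Therefore
$$\sum_{j=1}^{\tau}\big[(a_{j+N}-a_j)+(b_{j+N}-b_j)\big]=N\big(\ell(\alpha)+\ell(\eta^k\alpha)\big)\le NR\tau .$$
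For some $j$ the term in brackets is at most $NR$. The points where the two lines first meet $W_j$ are then both within distance $vNR$ of all of $W_j,\dots,W_{j+N}$. By Lemma \ref{pin}, $d(x,\eta^kx)\le D$, where $D$ depends only on $R$. Lemma \ref{apart} finishes the proof.
\end{proof}

\subsection{The uniform bound}

\begin{corollary}\label{key}
For every $L\ge1$ there are an integer $K$ and a negligible family $B(t)$ such that
$$\alpha\in\PP(t)\setminus B(t)\ \text{ and }\ \ell(\eta^k\alpha)\le Lt\quad\Longrightarrow\quad|k|\le K.$$
\end{corollary}

\begin{proof}
Let $B(t)$ be the family of Proposition \ref{efficient}, and apply Proposition \ref{close} with $R=(1+L)/\kappa$.
\end{proof}

\begin{corollary}\label{nosym}
If $k\neq0$, then $\eta^k$ does not preserve all periods.
\end{corollary}

\begin{proof}
By Proposition \ref{efficient} there is a closed orbit $\alpha$ with $|\alpha|>0$. If $\eta^k$ preserved periods, then $\ell(\eta^{mk}\alpha)=\ell(\alpha)$ for all $m$. This contradicts Proposition \ref{close} with $R=2\ell(\alpha)/|\alpha|$.
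\end{proof}

\section{Counting and Rigidity}\label{S5}

\subsection{Counting conjugacy classes}

\begin{proof}[Proof of Theorem \ref{count}]
Let $X(t)$ be the set of $\alpha\in\PP(t)$ for which there is $\beta\in\PP(t)$ with $\beta\neq\alpha$ and $[\beta]=[\alpha]^{\pm1}$. We show that $X(t)$ is negligible.

\smallskip
\noindent\textbf{Case I: $\Phi$ is not skew.} No orbit of $X(t)$ is solitary, so Proposition \ref{solitary} applies.

\smallskip
\noindent\textbf{Case II: $\Phi$ is skew and oriented.} Here $\beta=\eta^k\alpha$ with $k\ne0$. By Corollary \ref{key} with $L=1$,
$$X(t)\ \subset\ B(t)\ \cup\bigcup_{0<|k|\le K}\{\alpha\in\PP(t):\ell(\eta^k\alpha)\le t\}.$$
Each family in this finite union is negligible, by Lemma \ref{clocks} and Corollary \ref{nosym}.

\smallskip
\noindent\textbf{Case III: $\Phi$ is skew and not oriented.} Let $M_0$ be the double cover in which the flow is oriented. It is not Seifert fibered, because $M$ is not.

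An element which reverses the stable leaf space fixes only one stable leaf, hence at most one point of $\OO$. So a closed orbit which does not lift to a closed curve in $M_0$ is solitary. Consequently, if $\alpha\in X(t)$ and $\beta$ is as above, they lift to distinct closed orbits of $M_0$ with unchanged periods. The lifts can be chosen freely homotopic up to direction. The claim follows from Case II applied to $M_0$.

\smallskip
The orbits of $\PP(t)\setminus X(t)$ represent distinct classes. The number of closed trajectories of period at most $t$ which run more than once around an orbit is $O(t\,\#\PP(t/2))$. Hence
$$\#\PP(t)-\#X(t)\ \le\ C(t)\ \le\ \#\PP(t)+O\big(t\,\#\PP(t/2)\big),$$
which is the first statement. A transitive Anosov flow which is not a constant roof suspension is weak mixing, and then $\#\PP(t)\sim e^{ht}/ht$ by the theorem of Margulis \cite{Mar04,PP90}. This gives the second statement.
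\end{proof}

\subsection{Rigidity of the spectrum}
We prove a statement in which the equality of spectra is weakened to an inequality.

\begin{theorem}\label{rigid}
Let $\Phi$ and $\Psi$ be transitive Anosov flows on $M$ with the same entropy. Suppose that there is an orbit equivalence $\theta$ from $\Phi$ to $\Psi$ which is homotopic to the identity, and that $\LL_\Psi\le\LL_\Phi$. Then $\Phi$ and $\Psi$ are conjugate by a homeomorphism homotopic to the identity.
\end{theorem}

\begin{proof}
The notations $\PP(t)$ and $\eta$ refer to $\Phi$. By Property \ref{livsic}, it suffices to find an orbit equivalence homotopic to the identity which preserves direction and all periods.

\smallskip
\noindent\textbf{Case I: $\Phi$ is not an oriented skew flow.} The solitary orbits in $\PP(t)$ do not form a negligible family. If $\Phi$ is not skew, this follows from Proposition \ref{solitary}. If it is skew, we have just seen that the orbits which do not lift to $M_0$ are solitary. These make up asymptotically one half of $\PP(t)$, by the Chebotarev theorem of Parry and Pollicott \cite{PP86}.

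Let $\alpha$ be solitary. Then $\theta\alpha$ is the only closed trajectory of $\Psi$ representing either $[\alpha]$ or $[\alpha]^{-1}$, and these two classes are distinct. Since $\LL_\Psi([\alpha])\le\ell_\Phi(\alpha)$, the orbit $\theta\alpha$ represents $[\alpha]$, and $\ell_\Psi(\theta\alpha)\le\ell_\Phi(\alpha)$. In particular $\theta$ preserves direction. By Lemma \ref{clocks} it preserves all periods.

\smallskip
\noindent\textbf{Case II: $\Phi$ is an oriented skew flow.} Replacing $\theta$ by $\theta\eta$ if necessary, we assume that $\theta$ preserves direction. By Property \ref{livsic} there is $L\ge1$ with $\ell_\Phi(\beta)\le L\,\ell_\Psi(\theta\beta)$ for all closed orbits $\beta$.

Let $\alpha\in\PP(t)$. The closed trajectories of $\Psi$ in $[\alpha]$ are the orbits $\theta\eta^k\alpha$ with $k$ even. Since $\LL_\Psi([\alpha])\le\LL_\Phi([\alpha])\le t$, there is an even integer $k$, depending on $\alpha$, such that
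\begin{equation}\label{match}
\ell_\Psi(\theta\eta^k\alpha)\le t.
\end{equation}
For this $k$ we have $\ell_\Phi(\eta^k\alpha)\le Lt$.

If $M$ is not Seifert fibered, Corollary \ref{key} shows that $|k|\le K$ outside a negligible family. If $M$ is Seifert fibered, a nonzero even power of $\eta$ fixes every closed orbit, so again $k$ can be taken in a fixed finite set of even integers.

The whole family $\PP(t)$ is not negligible. Hence there is a single even $k$ for which the orbits $\alpha\in\PP(t)$ satisfying \eqref{match} are not negligible. By Lemma \ref{clocks}, the orbit equivalence $\theta\eta^k$ preserves all periods. It is homotopic to the identity, and it preserves direction because $k$ is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Flows with the same marked length spectrum have the same entropy, by \eqref{BF}. They also have the same set $P(\Phi)$. By Theorem \ref{top} they fall into finitely many classes under orbit equivalences homotopic to the identity, and into a single class under the stated hypothesis. By Theorem \ref{rigid}, two flows in the same class are conjugate by a homeomorphism homotopic to the identity.
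\end{proof}

\begin{proof}[Proof of Corollary \ref{contact}]
Anosov Reeb flows in dimension three preserve a volume form and are skew \cite{Bar01}. So Theorem \ref{main} gives a conjugacy $F$ homotopic to the identity.

A conjugacy between smooth volume preserving Anosov flows in dimension three is smooth, unless both are constant roof suspensions \cite{GRH22}. In the contact case this goes back to Feldman and Ornstein \cite{FO87}. So $F$ is a diffeomorphism. It takes the generating vector field and the strong stable and unstable bundles of the first flow to those of the second. The form $\lambda_i$ equals $1$ on the vector field and vanishes on these two bundles. Therefore $F^*\lambda_2=\lambda_1$.
\end{proof}

\section{Comments on the hypotheses and a question}

Two cases are not settled here.
\begin{enumerate}
\item \textbf{Non transitive flows.} The spectrum does not determine the flow in general. A time change supported in the wandering set alters no period, and both Theorem \ref{top} and the theorem of Liv\v{s}ic use transitivity. We have not studied the counting problem for these flows.

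\item \textbf{Periodic Seifert pieces.} Here we obtain only finiteness. Theorem \ref{rigid} holds for these flows, so the remaining ambiguity is the topological one in Theorem \ref{top}. That ambiguity is real: Barthelm\'e, Fenley and Mann \cite{BFeM} construct inequivalent transitive flows with the same set $P(\Phi)$ by modifying the flow in such a piece. We do not know whether periods can always tell these flows apart.
\end{enumerate}

\begin{question}
Are there two transitive Anosov flows on a closed $3$-manifold which have the same marked length spectrum and are not orbit equivalent?
\end{question}

\end{document}
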